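\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathfrak H}\newcommand{\Hc}{\mathcal H}
\newcommand{\FF}{\mathcal F}\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}\newcommand{\uu}{\mathfrak u}
\newcommand{\nn}{\mathfrak n}\newcommand{\mm}{\mathfrak m}
\newcommand{\sll}{\mathfrak{sl}_2}\newcommand{\dd}{\mathsf d}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Der}{\mathrm{Der}\,}
\newcommand{\gr}{\mathrm{gr}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Tr}{\mathrm{Tr}}\newcommand{\ov}{\overline}

\begin{document}
\title[Freeness in every modular degree]{Freeness in every modular degree for the relative completion of the fundamental group of $\mathcal M_{1,1}$}
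\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Beilinson's conjecture predicts generators of the motivic Lie algebra for every tensor product of motives of cusp forms. Do they act freely on the relative completion $\mathcal G_{1,1}$ of $\Gamma=\SL_2(\Z)$? Brown \cite{MMV} proved this for the generators which involve at most one cusp form, and conjectured it for all those of positive `elevation'. We prove freeness in the whole of this range, for the generators supplied by real Hodge theory.

\subsection{Background}
An \emph{eigenform} $f$ will mean a normalised cuspidal Hecke eigenform for $\Gamma$. Its weight is $2n_f+2$, and $V_f$ is its motive in the category $\Hc$ of Betti and de Rham realisations, with algebraic coefficients. For distinct $f_a$, the \emph{type}
\begin{equation}\label{type}
V=\Sym^{i_1}V_{f_1}\otimes\cdots\otimes\Sym^{i_r}V_{f_r}(d)
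\end{equation}
has \emph{modular degree} $\kappa=\sum i_a$ and \emph{elevation} $\ell=2d-2\sum i_a(n_{f_a}+1)$. Its weight is $-\kappa-\ell$. Put
$$e(V)=\dim\mathrm{Ext}^1_{\Hc\otimes\R}(\R,V)=\dim V^--\dim F^0V .$$
The conjecture of \cite[\S17.1]{MMV} asks for $e(V)$ generators of type $V$ whenever $\ell>0$, and asserts that together they generate a free Lie algebra. Theorems 1.1 and 1.2 of \cite{MMV} treat $\kappa=0$ and $\kappa=1$: these are the zeta elements $\sigma_{2n+1}$ and the modular elements $\sigma_f(d)$. Brown suggests that the Rankin--Selberg method should also handle $\kappa=2$ when $e(V)=1$. The problem is restated in \cite{DI}. The later papers \cite{Saad,Dor,Cla} concern the zeta elements and iterated Eisenstein integrals. I know of no published freeness theorem beyond $\kappa\le1$.

\subsection{Statement}
Let $M$ be the weight filtration at the base point $\partial/\partial q$, and let $\g$ be the completed associated graded of $\mathrm{Lie}\,\mathcal G_{1,1}$, over $\C$. The real mixed Hodge structure is encoded by one derivation $\nu$ of $\g$, the logarithm of Deligne's operator (\S\ref{sDel}). Up to sign, it is the logarithm of the unipotent part of the single-valued element of \cite[\S18]{MMV}.

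The types \eqref{type} are the irreducible representations of a pro-reductive group $S$, which acts on $\g$ once generators have been chosen (\S\ref{sRel}). Using $S$ amounts to enhancing $\Hc$ by Hecke operators, as in \cite[\S14.1]{MMV}, so that no independence of the $V_f$ need be assumed. The $V$-isotypical part of $\nu$ is an element
$$\nu_V\in V\otimes\Hom_S(V,\Der\g).$$
Let $E_V$ be the space of linear forms on $V$ which vanish on $F^0V+\ov F^0V$ and are anti-invariant under the real Frobenius $F_\infty$. It is dual to $\mathrm{Ext}^1_{\Hc\otimes\R}(\R,V)\otimes\C$, and has dimension $e(V)$. For $\xi\in E_V$ set
$$\sigma_V^\xi=(\xi\otimes\mathrm{id})\,\nu_V\ :\ V\longrightarrow\Der\g .$$

\begin{thm}\label{T1}
If $\ell(V)>0$, the map $\xi\mapsto\sigma^\xi_V$ is injective. Thus there are $e(V)$ independent generators of type $V$ acting on $\g$.
\end{thm}

\begin{thm}\label{T2}
These elements generate a free Lie algebra, even modulo inner derivations. That is, $\xi\otimes v\mapsto\sigma_V^\xi(v)$ extends to an injection
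$$\mathbb L\Big(\bigoplus_{\ell(V)>0}E_V\otimes V\Big)\ \hookrightarrow\ \Der\g/\ad(\g).$$
\end{thm}

Both theorems are unconditional, and hold for every choice of generators as in \S\ref{sRel}. One can also find free generators defined over $\ov\Q$, dual to any prescribed extension classes whose regulators form a basis (corollary \ref{Crat}).

\subsection{Examples}
For $\kappa\le1$ one obtains zeta and modular elements with complex coefficients, since the extensions of \cite[\S19]{MMV} have non-zero single-valued periods. For $V_f\otimes V_g(d)$ one obtains one generator in the unstable range and two in the stable range. All symmetric powers are covered too.

The method of geometric heads in \cite[\S21]{MMV} cannot prove theorem \ref{T2}. Take eigenforms $f,g,h$ of weights $12,16,30$, and $V=V_f\otimes V_g\otimes V_h(30)$. Then $\ell=2$, and $e(V)>0$ because the Hodge type $(-1,-4)$ occurs. A head would have $W$-degree greater than $-5$. It would therefore be a bracket of the three letters $f,g,h$, and would generate a three-dimensional $\sll$-module. But $\Sym^{10}\otimes\Sym^{14}\otimes\Sym^{28}$ contains no such module. So this generator has no head, contrary to an expectation in \cite[\S17.1]{MMV}.

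\subsection{Outlook}
We do not prove that the $\sigma_V^\xi$ survive in the abelianisation of the \emph{entire} Galois image. So we do not show that the corresponding extensions lie in the category generated by $\OO(\mathcal G_{1,1})$, which is the remaining content of Brown's generation conjecture. Our theorems concern specific lifts, whereas his theorem for $\kappa\le1$ is stated for arbitrary ones. The elevations $0$ and $-2$, which lie outside his conjecture, are not treated.

\subsection{Plan}
No special value is computed. We test $\nu_V$ on generators attached to auxiliary eigenforms of large weight. Part I contains the analysis. Part II expresses certain matrix coefficients of $\nu$ by Toeplitz operators. Part III shows that these do not all vanish, and deduces freeness by a combinatorial argument.

Several ideas are borrowed. The matrix coefficients are those of a Magnus representation, as in Morita's trace \cite{Mor}; compare also Goncharov's Hodge correlators \cite{Gon}. Lemma \ref{Lcomp} is a form of Berezin's calculus \cite{Ber}, proved with the extremal projector of $\sll$. Proposition \ref{PHecke} is a qualitative relative of the quantum variance theorem of Luo and Sarnak \cite{LS}. The pole isolated in lemma \ref{Lpole} is modelled on the total energy pole of the physics literature \cite{Raju}.

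\section{Basic notation and reminders}

Write $\tau=x+iy\in\HH$, $q=e^{2\pi i\tau}$, $d\mu=y^{-2}dx\,dy$, and let $X$ be the orbifold $\Gamma\backslash\HH$. An eigenform is \emph{$B$-good} if its Fourier coefficients $a_1,\dots,a_B$ are all non-zero.

\subsection{Polynomials}
Let $U_n$ be the $\SL_2$-module of polynomials in $\zeta$ of degree $\le2n$, viewed as a variation of Hodge structure of weight zero. At $\tau$, the vector
$$v_s=y^{-n}(\zeta-\tau)^{n+s}(\zeta-\ov\tau)^{n-s},\qquad |s|\le n,$$
has type $(s,-s)$ and constant norm. We call $(v_s)$ the \emph{Hodge frame} and $s$ the \emph{spin}. At $\partial/\partial q$ the limit structure is split, and $\zeta^{n+s}$ has type $(s,s)$. The logarithm of the monodromy at the cusp is $N_0=\pm\partial/\partial\zeta$.

Expanding $2iy=(\zeta-\ov\tau)-(\zeta-\tau)$ gives the following rule. The $v_s$-coordinate of $(\zeta-\tau)^\alpha(\zeta-\ov\tau)^\beta$ is a non-zero multiple of $y^{\alpha+\beta-n}$ if $\alpha\le n+s$ and $\beta\le n-s$, and is zero otherwise. If moreover $\alpha\le2N^+$ and $\beta\le2N^-$, with $N^++N^-=n$, then
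\begin{equation}\label{loss}
\alpha+\beta-n\ \le\ n-|s-N^++N^-|,
\end{equation}
with equality for exactly one pair $(\alpha,\beta)$.

\subsection{Deligne's operator}\label{sDel}
Call a type $(p,q)$ \emph{negative} if $p,q\le-1$. We use the following from \cite{Del}. A complex vector space $E$ with three finite opposed filtrations $M,F,\ov F$ has two functorial splittings $a_F,a_{\ov F}:\gr^ME\to E$. They respect $(M,F)$ and $(M,\ov F)$ respectively. If $\dd=a_{\ov F}^{-1}a_F$, then $\log\dd$ has only negative types. This is a tensor equivalence with bigraded spaces carrying such an operator. Real structures correspond to conjugations with $\ov\dd=\dd^{-1}$.

Let $E$ be bigraded, with split filtrations $F_0,\ov F_0$, and let $g-1$ lower the weight. There is a unique factorisation
\begin{equation}\label{Gauss}
g=g'\,D\,g'',
\end{equation}
where $g'-1$, $D-1$, $g''-1$ lower the weight and have, respectively, types with $q\ge0$, negative types, and types with $p\ge0$. By induction on the weight, the factors are universal polynomials in the bigraded components of $g$. As $g'$ fixes $\ov F_0$ and $g''$ fixes $F_0$, Deligne's operator for $(F_0,g^{-1}\ov F_0)$ is $D$.

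\subsection{Relative completion}\label{sRel}
Put $L_f=V_f(n_f+1)$. It has a basis of conjugate vectors $e_f^+,e_f^-$ of types $(-n_f-1,n_f)$ and $(n_f,-n_f-1)$, and $\bigwedge^2L_f\cong\Q(1)$. Put
$$H_f=L_f\otimes U_{n_f},\qquad H=\prod_fH_f\times\prod_{n\ge1}\Q(n+1)\otimes U_n .$$
Elements of the factors of $H$ are called cuspidal or Eisenstein \emph{letters}. By \cite{Hain} (see \cite[\S13]{MMV}), we may fix an isomorphism
$$\g=\sll\ltimes\uu,\qquad \uu=\mathbb L(H)^\wedge,$$
which respects the rational Betti structure, the Hodge types and $F_\infty$. Let
$$S=\{(t,(g_f))\in\mathbb G_m\times\textstyle\prod_f\mathrm{GL}(L_f):\det g_f=t\},$$
where $t$ acts on $\Q(1)$. This group acts on $\g$, and contains $F_\infty$ and the torus defining the Hodge types. The type \eqref{type} is $\bigotimes\Sym^{i_a}L_{f_a}(\ell/2)$.

Let $\nu=\log\dd\in\Der\g$. As $F_\infty$ exchanges $F$ and $\ov F$, it sends $\nu$ to $-\nu$. A derivation $\sigma$ of $\g$ with image in $\uu$, such as $\nu$, is uniquely of the form
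\begin{equation}\label{bdelta}
\sigma=\ad(b)+\delta ,
\end{equation}
where $\delta$ kills $\sll$ and $b\in\uu$ has no $\sll$-invariant component. This decomposition is $S$-equivariant. Following Brown, we call $\delta$ the \emph{arithmetic part}.

We need two theorems of Hain \cite[\S\S7--8]{Hain}, \cite{HainDB}. First, real Hodge representations $E$ of $\mathcal G_{1,1}$ are equivalent to admissible variations $\mathbb E$ on $X$ whose graded quotients are sums of the $U_n$ tensored with constant Hodge structures. Parallel transport is a morphism for the mixed Hodge structure on the path torsors. Secondly, $H^1(\mathcal G_{1,1},E)\cong H^1(X,\mathbb E)$ as mixed Hodge structures, the right-hand one being that of \cite{SZ}.

\bigskip
\begin{center}\Large\bf Part I: Analysis in large weight\end{center}

\section{Toeplitz operators}

Let $d(\tau)$ be the hyperbolic distance from $i$, and let $\FF_C$ be the space of functions on $\HH$ with finite norm $\sup|u|e^{-Cd}$. A \emph{symbol} is a smooth function whose derivatives of all orders with respect to $y\partial_x,y\partial_y$ lie in a single $\FF_C$. The Maass operators in weight $k$ are
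$$\partial_\pm=\pm iy\partial_x+y\partial_y\pm k/2 .$$
They change the weight by $\pm2$, obey the Leibniz rule, and satisfy $[\partial_-,\partial_+]=-k$. The kernel of $\partial_-$ consists of the functions $y^{k/2}\phi$ with $\phi$ holomorphic. The Bergman projection $\Pi_k$ onto it has kernel
$$\frac{k-1}{4\pi}\Big(\frac{2i\sqrt{\mathrm{Im}\,z\ \mathrm{Im}\,\tau}}{z-\ov\tau}\Big)^k,\quad\hbox{of modulus}\quad\frac{k-1}{4\pi}\cosh^{-k}(r/2),$$
where $r=\mathrm{dist}(z,\tau)$. For large $k$ it is uniformly bounded on $\FF_C$, and $\Pi_k\partial_+=0$.

\subsection{Composition}
Fix integers $s_1,\dots,s_l$. Put $k_0=k$ and $k_a=k_{a-1}+2s_a$, where $k$ tends to infinity through even integers.

\begin{lem}\label{Lcomp}
Let $h_1,\dots,h_l$ be symbols with exponent $C$. There are symbols $G_a$, given by universal multilinear expressions in the derivatives of the $h_b$, such that for all $A$ and $C'$,
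$$\Pi_{k_l}h_l\cdots\Pi_{k_1}h_1\Pi_{k_0}=\Pi_{k_l}\Big(\sum_{a<A}k^{-a}G_a\Big)\Pi_{k_0}+O(k^{-A})$$
as operators from $\FF_{C'}$ to $\FF_{C'+lC}$.
\end{lem}

\begin{proof}
By induction we may take $l=2$. Give $h_a$ the weight $2s_a$, and let $u=\Pi_{k_0}u$ have norm one. Differentiating the kernel gives $\partial_+^au=O(k^{a/2})$. Put $c_0=1$, $c_a=c_{a-1}/(a(k_1-a-1))$, and
$$v=\sum_{a\le A}c_a\,\partial_+^a\big((\partial_-^ah_1)u\big).$$
Then $\Pi_{k_1}v=\Pi_{k_1}(h_1u)$. By the commutation relation $\partial_-v$ telescopes to $c_A\partial_+^A((\partial_-^{A+1}h_1)u)$, which is $O(k^{-A/2})$. The Cauchy--Pompeiu formula, in the disc model centred at $z$, gives
$$|v-\Pi_{k_1}v|(z)\ll\int_\HH|\partial_-v|\,\cosh^{-k_1}(r/2)\coth(r/2)\,d\mu .$$
Hence $\Pi_{k_1}(h_1u)=v+O(k^{-A/2})$. Finally, $\Pi_{k_2}\partial_+=0$ gives
$$\Pi_{k_2}(h_2v)=\Pi_{k_2}\Big(\sum_{a\le A}(-1)^ac_a(\partial_+^ah_2)(\partial_-^ah_1)\,u\Big).$$
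Expand the $c_a$ in powers of $1/k$, and note that $A$ is arbitrary.
\end{proof}

\subsection{Fourier modes}
Fix $n\ge1$ and consider products
\begin{equation}\label{prod}
\varrho(k)\,\Pi_{k_l}h_l\cdots\Pi_{k_1}h_1\Pi_{k_0},\qquad h_a=y^{c_a}q^{m_a}\ov q^{\,m'_a},
\end{equation}
with $\varrho$ a rational function, $c_a\in\Z$, $m_a,m'_a\ge0$, $k_l=k_0$ and $\sum m_a=\sum m_a'=n$. Call an index $a$ \emph{central} if $m'_b=0$ for all $b<a$ and $m_b=0$ for all $b>a$. Call the product \emph{ordered} if it has a central index. Equivalently, there are no $a<b$ with $m'_a>0$ and $m_b>0$. The central indices then form an interval. Those before it are \emph{early}, and those after it are \emph{late}.

\begin{lem}\label{Lpole}
For $\omega>n$, the product \eqref{prod} multiplies $u_\omega=y^{k/2}e^{2\pi i\omega\tau}$ by a scalar, which for fixed large $k$ is a rational function of $\omega$.

(i) For an ordered product with $\varrho(k)\neq0$, its pole at $\omega=-n$ has order
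$$k-1+\sum_{\rm early}s_a+\sum_{\rm central}c_a-\sum_{\rm late}s_a .$$

(ii) Suppose that a finite sum of products \eqref{prod} is $O(k^{-A})$ from $\FF_0$ to $\FF_C$, for every $A$. Then the multipliers of its ordered terms add up to zero, identically in $\omega$, for all large $k$.
\end{lem}

\begin{proof}
Let $\omega_a=\omega+\sum_{b\le a}(m_b-m'_b)$. On a single Fourier mode, $\Pi_k$ is computed by a Gamma integral. Thus the $a$-th factor changes the frequency from $\omega_{a-1}$ to $\omega_a$, and multiplies by
$$\frac{\Gamma(t_a)}{\Gamma(k_a-1)}\ \frac{(4\pi\omega_a)^{k_a-1}}{(4\pi(\omega_{a-1}+m_a))^{t_a}},\qquad t_a=\frac{k_{a-1}+k_a}2+c_a-1 .$$
We have $\omega_{a-1}+m_a=\omega+n$ exactly when $a$ is central, and $\omega_a=\omega+n$ exactly when both $a$ and $a+1$ are central. This gives (i).

The multiplier has the form $P(k,\omega)Q(\omega)^k$, with $P$ rational and
$$Q=\prod_a\frac{\omega_a}{\omega_{a-1}+m_a}.$$
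For an ordered product $Q$ telescopes to $\omega/(\omega+n)$. For any other, $Q$ has no pole at $-n$. Now put $\omega=k/(4\pi y_0)$, so that $|u_\omega|$ is maximal at $iy_0$. By hypothesis the total multiplier is $O(k^{-A})$ for each fixed $y_0>0$ and all $A$. Since $Q(\infty)=1$, it is also meromorphic in $1/k$ near $0$, locally uniformly in $y_0$. So it vanishes on an open set of real pairs $(k,\omega)$, hence identically. For generic $\omega$, distinct $Q$ take distinct positive values, and the functions $k\mapsto Q(\omega)^k$ are linearly independent over $\C(k)$. This proves (ii).
\end{proof}

\section{Testing against Hecke eigenforms}

For an eigenform $\varphi$ of weight $k$, let $u_\varphi$ be $y^{k/2}\varphi$ scaled to have $L^2$-norm one.

\begin{prop}\label{PHecke}
Let $G_a$, for $a\ge a_0$, be smooth functions on $X$ which decrease rapidly at the cusp, with all their derivatives. Suppose that for some $B,C$ and every $A$,
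$$\int_X\Big(\sum_{a<A}k^{-a}G_a\Big)|u_\varphi|^2d\mu=O(k^{C-A})$$
for all $B$-good $\varphi$ of large weight $k$. Then $\int_0^1G_a(x+iy)\,dx=0$ for all $a$ and $y$.
\end{prop}

In particular there are infinitely many $B$-good eigenforms, since otherwise the hypothesis would be empty.

\begin{proof}
We may assume $B\ge2$. Let $\lambda_\varphi(m)=a_m(\varphi)m^{(1-k)/2}$. By the Hecke relations,
$$\prod_{m\le B}\lambda_\varphi(m)^2=\sum_tc_t\,\lambda_\varphi(t^2).$$
Here the $c_t\ge0$ do not depend on $\varphi$, and $t$ runs over a finite set of integers with no prime factor above $B$. Let $t'$ be prime to $B!$. Multiply the hypothesis by this product and by $\lambda_\varphi(t'^2)$, and sum over \emph{all} $\varphi$ of weight $k$. The resulting asymptotic expansion in $k$ is zero.

To compute it, use the kernel of the Hecke operator \cite{Z1}:
$$\sum_\varphi\lambda_\varphi(m)|u_\varphi(\tau)|^2=\frac{k-1}{8\pi\sqrt m}\sum_{ad-bc=m}\Big(\frac{2\sqrt m}{a+d-i(c|\tau|^2+(d-a)x-b)/y}\Big)^k .$$
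The term of $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ has modulus $\cosh^{-k}(\frac12\mathrm{dist}(\tau,\gamma\tau))$. Integrate against a rapidly decreasing $G$, with $m$ fixed.

If $\gamma$ is neither scalar nor elliptic, then $\mathrm{dist}(\tau,\gamma\tau)\gg1/y$ on the standard fundamental domain. Splitting the domain at $y=k^{1/4}$ shows that these terms contribute $O(k^{-A})$ for all $A$. The scalar terms give a multiple of $(k-1)\int G$. An elliptic class of trace $2\sqrt m\cos\theta$ and fixed point $z_\gamma$ unfolds to a multiple of
$$(k-1)\int_1^\infty G^\natural(w)(\cos\theta\mp iw\sin\theta)^{-k}dw,$$
where $G^\natural(\cosh r)$ is the mean of $G$ on the circle of radius $r$ about $z_\gamma$. Integration by parts gives $e^{\pm ik\theta}$ times an asymptotic series in $1/k$. For $\theta=\pi/2$ this series is a constant times $(\mathcal BG)(z_\gamma)$. Here $\mathcal B=1+\sum_{a\ge1}k^{-a}P_a(\Delta)$, for universal polynomials $P_a$ in the Laplacian.

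Distinct characters of $k\in2\Z$ are independent, so the coefficient of $i^k$ vanishes separately. Matrices of trace zero and determinant $m$ correspond to binary quadratic forms of discriminant $-4m$. Let $\Tr_D(G)$ be the sum of $G$ over the classes of positive forms of discriminant $-D$, weighted by the inverse orders of their stabilisers. We have shown that every coefficient $G'$ of the formal series $\mathcal B\sum k^{-a}G_a$ satisfies
\begin{equation}\label{CM}
\sum_tc_t\,t^{-1}\,\Tr_{4t^2t'^2}(G')=0\qquad\hbox{for all $t'$ prime to $B!$.}
\end{equation}
Let $T_p$ be the Hecke correspondence of degree $p+1$. One has (\cite{Z2}, proof of Theorem 5)
$$\Tr_D(T_pG)=\Tr_{p^2D}(G)+\big(\tfrac{-D}p\big)\Tr_D(G)+p\,\Tr_{D/p^2}(G).$$
For $p>B$ and $D=4t^2t'^2$, the Legendre symbol does not depend on $t$. So \eqref{CM} implies $\mathfrak t(TG')=0$ for every polynomial $T$ in the $T_p$ with $p>B$, where $\mathfrak t=\sum c_tt^{-1}\Tr_{4t^2}$ is a non-zero positive measure of finite support.

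Insert the spectral expansion of $G'$. It converges absolutely, and defines a finite complex measure on the space $\prod_{p>B}[-p-1,p+1]$ of systems of eigenvalues. This measure kills all polynomials, so it is zero. The discrete spectrum contributes only atoms. The continuous spectrum contributes none, because $r\mapsto(2\sqrt p\cos(r\log p))_p$ is injective for $r>0$. Hence
$$\langle G',E(\cdot,s)\rangle\ \mathfrak t(E(\cdot,s))=0\qquad\hbox{on }\mathrm{Re}\,s=\tfrac12 ,$$
where $E$ is the real analytic Eisenstein series. The second factor is meromorphic and positive for $s>1$, so the first vanishes on this line. By unfolding, $G'$ has constant term zero. Finally, $\mathcal B$ is invertible and commutes with taking constant terms.
\end{proof}

\bigskip
\begin{center}\Large\bf Part II: Hodge theory\end{center}

\section{An auxiliary variation}\label{sVar}

Until \S\ref{sFree} we fix a type $V$, with $\ell=2\rho+2>0$. Let $\Sigma$ be the set of its eigenforms. List them with multiplicity as $f_1,\dots,f_\kappa$, and put
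$$N_V=\sum n_{f_i},\qquad w=\kappa+\ell,\qquad n_0=2N_V+3w .$$
Fix two distinct eigenforms $\chi,\psi$ with $n_\chi,n_\psi\ge n_0$.

\subsection{An algebra}
Let $R_0=\Sym\big(H_\psi\oplus\bigoplus_{f\in\Sigma}H_f\big)$, and let
$$R_1=\bigoplus_a\Sym^aL_\chi\otimes U_{an_\chi}\ \oplus\ \bigoplus_{a,b}\Sym^aL_\chi\otimes L_\psi\otimes\Sym^bL_\chi\otimes U_{(a+b)n_\chi+n_\psi}.$$
This is the quotient of the tensor algebra on $H_\chi\oplus H_\psi$ in which the polynomials in $\zeta$ are multiplied together, the $\chi$-letters commute, and words with two $\psi$-letters vanish. Let $R$ be $R_0\otimes R_1$ modulo words of length $>w$. Define an algebra homomorphism
$$\pi:T(H)^\wedge\longrightarrow R$$
as follows. The letters of $\Sigma$ go to $R_0$, and those of $\chi$ to $R_1$. A $\psi$-letter $z$ goes to $z\otimes1+1\otimes z$. All other letters go to zero.

For a monomial of $R$, let $a^\pm$ be the number of its letters $e^\pm_\theta$, let $N^\pm$ be the sum of the corresponding $n_\theta$, and put $N=N^++N^-$. If it has spin $s$, its type at $\tau$ is
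\begin{equation}\label{eps}
(\epsilon-a^+,\,-\epsilon-a^-),\qquad\hbox{where }\epsilon=s-N^++N^- .
\end{equation}

Let $\nn\subset R$ be the Lie algebra generated by the elements of length one. Each of its homogeneous pieces is a multiple of $U_N$. Write $\nn=\nn^+\oplus\mm\oplus\nn^-$, where $\nn^\pm$ consists of the pieces with $a^\mp=0$. The pieces of the ideal $\mm$ lie in $R_1$, contain its $\psi$-letter, and have $N^\pm\ge n_0$. In particular $\mm R\mm=0$. At $\partial/\partial q$, the vector $\zeta^{N+s}$ in a piece has type
\begin{equation}\label{cusptype}
(s-N^++N^--a^+,\ s+N^+-N^--a^-).
\end{equation}

\begin{lem}
Write $\nu=\ad(b)+\delta$ as in \eqref{bdelta}. Then $\pi\delta=0$ and $\pi(b)\in\mm$.
\end{lem}

\begin{proof}
Both $b$ and $\delta$ have negative types. By \eqref{cusptype}, $\nn^\pm$ has no vector of negative type, so $\pi(b)\in\mm$. An $\sll$-equivariant map from $e_\theta^+\otimes U_N$ to a piece of $\nn$ has type $(1-a^++2N^-,\,-a^--2N^-)$. If $a^-=0$ the second entry is zero, and otherwise the first is positive. The letters $e^-_\theta$ are symmetric. A map from an Eisenstein letter has weight $2N+2-a^+-a^->0$. So none of these maps has negative type.
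\end{proof}

Let $\g$ act on $U_j\otimes R$, with $\uu$ acting by left multiplication through $\pi$. By the lemma, and since $\ov b=-b$, the Deligne operator $\exp\pi(b)$ makes this a real Hodge representation. Denote the corresponding variation by $\mathbb E_j=U_j\otimes\mathbb E_0$. Its weight filtration is given by minus the length. Let $F_0,\ov F_0$ be the filtrations of the split variation $U_j\otimes R$. We call a function or form on $\HH$ \emph{moderate} if its norm in the Hodge frame lies in some $\FF_C$, with $C$ independent of $j$.

\subsection{The Hodge filtrations}
Define $g_+:\HH\to\exp\nn^+$ by
$$dg_+=g_+\sum_\theta\theta(\tau)\,\pi\big(e_\theta^+\otimes(\zeta-\tau)^{2n_\theta}\big)\,d\tau,\qquad g_+(i\infty)=1 ,$$
and let $g_-$ be its complex conjugate. The Fourier coefficients of $g_+$ are polynomials in $\zeta-\tau$, with one variable $\zeta$ for each tensor factor.

\begin{lem}\label{Lnormal}
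For a suitable scaling of the $e^\pm_\theta$, there is a flat trivialisation of $\mathbb E_j$ over $\HH$ in which the local monodromy is $\exp N_0$ and
$$F=\mathbf g_+F_0,\qquad\ov F=\mathbf g_-\ov F_0,\qquad\mathbf g_\pm=g_\pm(1+\eta_\pm).$$
Here $\mathbf g_\pm$ are moderate and independent of $j$, and $\eta_\pm$ take values in $\mm$. On each piece of $\mm$,
$$\eta_+=\sum_{m\ge0}q^mP^+_m(\zeta-\tau),\qquad\eta_-=\sum_{m\ge0}\ov q^{\,m}P^-_m(\zeta-\ov\tau),\qquad\deg P_m^\pm<2N^\pm+a^\pm .$$
\end{lem}

\begin{proof}
It suffices to treat $j=0$. Start with the trivialisation given by $a_F$ at $\partial/\partial q$. The logarithm of the local monodromy is $N_0+N'$, with $N'\in\nn$ of type $(-1,-1)$. By \eqref{cusptype}, $N'$ lies in $\mm$ and has no component with $s=N$. Hence $N'=[c,N_0]$ for some $c\in\mm$ of type $(0,0)$. Changing the trivialisation by $1+c$, we may assume $N'=0$.

Transport along a point of $F^0$ of the path torsor respects $F$. Therefore $F(\tau)\in\exp(\nn)F_0(\tau)$. The stabiliser of $F_0(\tau)$ is $\exp F_0^0\nn$. By \eqref{eps}, $F_0^0\nn$ is the sum of $\nn^-$ and of the polynomials in $\mm$ divisible by $(\zeta-\tau)^{2N^++a^+}$. Thus $F=g(1+\eta_+)F_0$ for unique holomorphic functions $g\in\exp\nn^+$ and $\eta_+\in\mm$, the latter of the stated degree. By admissibility, their coefficients in powers of $\zeta-\tau$ are holomorphic in $q$ at $q=0$, where $g=1$.

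Griffiths transversality modulo $\mm$ puts $g^{-1}dg$ in $F_0^{-1}\nn^+$. This is spanned by single letters times $(\zeta-\tau)^{2N}$. By $\Gamma$-equivariance the coefficients are cusp forms, whose Eichler--Shimura classes are the components of the tautological cocycle $\Gamma\to H$. Hence $g=g_+$ after scaling the $e_\theta^+$.

Our trivialisation differs from its conjugate by an element of $1+\mm$, because $\pi(b)\in\mm$. The same argument therefore applies to $\ov F$.

Finally, the monodromy of $\gamma\in\Gamma$ on $R$ is bounded by a power of $\|\gamma\|$. This follows from the Euclidean algorithm, since the local monodromy is unipotent. So $F(\tau)$ is the image of $F_0(\tau)$ under an element of $\exp\nn$ of moderate size. The coordinates $g,\eta_+$ are polynomials in this element and $\tau$, so they are moderate.
\end{proof}

Put
$$h=\mathbf g_-^{-1}\mathbf g_+=g_-^{-1}g_++\big(g_-^{-1}g_+\eta_+-\eta_-g_-^{-1}g_+\big).$$
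Fix a basis $\{r\}$ of $R$ consisting of monomials in the Hodge frame. By Cauchy's estimates, the coordinates $h_r$ are symbols. Expand $h-1$ into \emph{terms}, which are multiples of $y^cq^m\ov q^{\,m'}r$. There are finitely many for each $(m,m')$. Call those from $g_-^{-1}g_+$ \emph{regular}, and the others \emph{exceptional}. By \eqref{loss} and lemma \ref{Lnormal}:
\begin{itemize}
\item[(R)] A regular term has $c\le N-|\epsilon|$. It has $m=0$ if and only if $a^+=0$, and $m'=0$ if and only if $a^-=0$.
\item[(E)] An exceptional term contains the $\psi$-letter of $R_1$. It has $N^\pm\ge n_0$ and $c\le N-2n_0+w$.
\end{itemize}
Moreover, every term which contains a letter of $R_0$ has $m+m'>0$.

\section{The cohomology of the auxiliary variation}\label{sCoh}

\subsection{The holomorphic part}
Let $j$ be large, and put $k=2j+2$ and $k_r=k+2s(r)$. By the Clebsch--Gordan rule,
$$U_j\otimes R=\bigoplus_r\iota_r(U_{j+s(r)}),$$
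where $\iota_r$ sends the top vector $v_{j+s(r)}$ to the projection $\mathbf v_r$ of $v_j\otimes r$ onto the space of highest vectors. Use the basis of $U_j$ obtained by applying the lowering operator to $v_j$. Then, within a bounded distance of the top spin, this change of basis and its inverse are rational in $j$.

The graded quotients of $\mathbb E_j$ have cohomology only in degree one. By Eichler--Shimura, the types of $H^1(X,\mathbb E_j)$ lie within a bounded distance of $(j,-j)$, $(-j,j)$ or $(j,j)$. Those of the first kind form a complex mixed Hodge substructure
$$\mathcal C=F^0M_1H^1(X,\mathbb E_j),\qquad\gr^M\mathcal C=\bigoplus_rS_{k_r}(\Gamma).$$
The type of the $r$-th summand is $(j+1,-j)$ plus \eqref{eps}. Its weight is $1-\mathrm{length}(r)$.

Fix a large constant $C$. Let $\OO$ be the space of tuples $u=(u_r)$ with $u_r\in\FF_{C\,\mathrm{length}(r)}$ and $y^{-k_r/2}u_r$ holomorphic, bigraded in the same way. It contains $\gr^M\mathcal C$. Put
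$$\iota(u)=\sum_ru_r\,\mathbf v_r\,d\tau/y ,$$
a holomorphic form. For a moderate $(1,0)$-form $\Phi$, let $\mathrm{pr}(\Phi)_r$ be $\Pi_{k_r}$ applied to the coefficient of $\mathbf v_r\,d\tau/y$ in $\Phi$. Define an operator on $\OO$ by
$$T(h)=\mathrm{pr}\circ h\circ\iota .$$
Then $T(1)=1$, and $T$ respects types and the grading by letters. The entries of $T(h)$ are combinations of the operators $\Pi_{k_{r''}}h_r\Pi_{k_{r'}}$ with $s(r'')=s(r)+s(r')$, whose coefficients are rational in $k$. Its $(r,1)$ entry is exactly $\Pi_{k_r}h_r\Pi_k$.

\begin{prop}\label{Pcomp}
Let $D$ be the middle factor of $T(h)$ in \eqref{Gauss}. Its restriction to $\gr^M\mathcal C$ is Deligne's operator of $\mathcal C$.
\end{prop}

\begin{proof}
We construct a map $\alpha:(\mathcal C,M,F,\ov F)\to(\OO,M,F_0,T(h)^{-1}\ov F_0)$ which respects the filtrations and induces the inclusion on $\gr^M$. The proposition then follows from \S\ref{sDel}.

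\emph{Poincar\'e series.} Let $\Psi$ be a holomorphic form on $\HH$ with values in $F^{j-O(1)}\mathbb E_j$ and norm $O(e^{-(j-O(1))d})$. Since the monodromy on $R$ has polynomial growth, the sum of its $\Gamma$-translates converges and is moderate. Write this sum in the frames $\mathbf g_+\iota_r((\zeta-\tau)^a)$. Those which occur have norm at least $y^{j-O(1)}$ at the cusp. So the coefficients, which are periodic and holomorphic, are $O(q)$. Thus the sum decreases rapidly, and its class comes from $H^1_c$. The same holds for antiholomorphic forms with values in $\ov F^{\,j-O(1)}\mathbb E_j^\vee$.

Apply this to $\Psi=\mathbf g_+\iota(u)$, where $u$ is a Bergman kernel placed in a summand $r$ of type $(p,q)$. The class lies in $F^p$. It lies in $M_{p+q}$ because $H^1_c$ raises weights by at most one. Its image in $\gr^M$ is the usual Poincar\'e series of the kernel, and these span $S_{k_r}(\Gamma)$. We obtain forms $\Phi$ whose classes are a basis of $\mathcal C$ adapted to $F$ and $M$.

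\emph{Definition of $\alpha$.} Each such $\Phi$, with values in $F^{p-1}$, can be written on $\HH$ as
\begin{equation}\label{BGG}
\Phi=\mathbf g_+\iota(u)+d\beta ,
\end{equation}
with $u\in F_0^p\OO$ and $\beta$ holomorphic and moderate. This is the usual reduction to the top Hodge piece. Indeed, in the frame $\mathbf g_+$ the connection is $d+\Omega$, where $\Omega$ is moderate, lies in $F_0^{-1}$ and raises the length. In the lowest length, the identity
$$d\big(\phi\,(\zeta-\tau)^{a+1}\big)=-(a+1)\phi\,(\zeta-\tau)^ad\tau+\phi'(\zeta-\tau)^{a+1}d\tau$$
raises the exponent $a$ until it is maximal. The resulting terms in $\Omega$ stay in $F_0^{p-1}$ and are longer, so we can iterate. The number of steps is bounded, and Cauchy's estimates preserve moderate growth. Set $\alpha[\Phi]=u$. Then $\alpha$ respects $F$ and $M$ and induces the inclusion on $\gr^M$.

\emph{The filtration $\ov F$.} Let $r$ be a summand of type $(p,q)$, and let $z\in\HH$. By the formula for the Bergman kernel,
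$$\mathrm{pr}(\mathbf g_-^{-1}\Phi)_r(z)=\int_\HH\Phi\wedge\Psi_{r,z},$$
where $\Psi_{r,z}$ is antiholomorphic, has values in $\ov F^{-q}\mathbb E_j^\vee$, and decays as above. By Stokes' theorem $d\beta$ contributes nothing, so \eqref{BGG} shows that the left-hand side is $(T(h)\alpha[\Phi])_r(z)$. By unfolding, the right-hand side is the cup product of $[\Phi]$ with the Poincar\'e series of $\Psi_{r,z}$. By strictness, the latter lifts to $\ov F^{1-q}H^1_c(X,\mathbb E_j^\vee)$. Since $\ov F^2H^2_c(X)=0$, this cup product vanishes on $\ov F^{q+1}\mathcal C$. Hence $T(h)\alpha$ maps $\ov F$ into $\ov F_0$.
\end{proof}

\subsection{Matrix coefficients of derivations}
Let
$$U_*=U_{n_{f_1}}\otimes\cdots\otimes U_{n_{f_\kappa}}\otimes U_{n_\psi}\otimes U_{2\rho n_\chi+n_\psi}.$$
Define $\lambda:R\to V\otimes U_*$ as follows. In $R_0$, take the component with letters $f_1,\dots,f_\kappa,\psi$, viewed as a symmetric tensor. In $R_1$, take the component $\Sym^\rho L_\chi\otimes L_\psi\otimes\Sym^\rho L_\chi\otimes U_{2\rho n_\chi+n_\psi}$. Contract the two copies of $L_\psi$, and the two copies of $\Sym^\rho L_\chi$, by the polarisations. This produces $\Q(\rho+1)$. Then project $\bigotimes L_{f_i}(\rho+1)$ onto $V$.

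Let $\varphi\notin\Sigma\cup\{\chi,\psi\}$ be an eigenform with $n_\varphi=j$, and let $\delta'$ be an $\sll$-equivariant derivation of $\uu$. For $z\in H_\varphi$, the part of $\delta'(z)$ which is linear in $H_\varphi$ is uniquely $\sum\ad(J_a)(z_a)$. Here $z_a$ runs over a basis of $H_\varphi$, and the $J_a$ are associative series in the other letters. The map $z\mapsto\sum\lambda\pi(J_a)\otimes z_a$ defines
$$J_\varphi(\delta')\ \in\ \mathrm{End}(L_\varphi)\otimes V\otimes\Hom_{\sll}(U_j,U_*\otimes U_j).$$
This is $S$-equivariant in $\delta'$, with trivial action on the last factor. Write $J_\varphi^{\pm\pm}$ for its two diagonal entries in the basis $e^\pm_\varphi$.

Let $\xi\in V^\vee$, and let $\upsilon$ be a linear form on the spin zero part of $U_*$. Put
\begin{equation}\label{Dk}
D_k=\sum_{s(r)=0}(\xi\otimes\upsilon)(\lambda r)\ (\log D)_{r,1}.
\end{equation}

\begin{cor}\label{Cdiag}
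The operator $D_k$ preserves $S_k(\Gamma)$. If $\delta$ is the arithmetic part of $\nu$ and $\xi J_\varphi^{++}(\delta)=0$, then $\langle D_ku_\varphi,u_\varphi\rangle=0$.
\end{cor}

\begin{proof}
By Hain's theorem, $\gr^MH^1(X,\mathbb E_j)=H^1(\g,U_j\otimes R)=\Hom_{\sll}(H,U_j\otimes R)$. Inner derivations act trivially on cohomology, so $\log\dd$ acts by $c\mapsto-c\circ\delta$. The form $\varphi$ in the summand $r=1$ is the cocycle $c$ which sends $e_\varphi^+\otimes u$ to $u\otimes1$ and kills the other letters. Since $c(\ad(J)z)=\pi(J)c(z)$, the restriction of $\lambda c\delta$ to $e_\varphi^+\otimes U_j$ is $J_\varphi^{++}(\delta)$. Now apply proposition \ref{Pcomp}, noting that $r\mapsto\iota_r$ is injective and commutes with $\lambda$.
\end{proof}

\bigskip
\begin{center}\Large\bf Part III: The Galois elements\end{center}

\section{Non-vanishing}

\begin{thm}\label{Tnv}
Let $V,\chi,\psi$ be as in \S\ref{sVar}, with $\psi$ $(\kappa+1)$-good. Let $\delta$ be the arithmetic part of $\nu$, and let $\xi\ne0$ vanish on $F^0V+\ov F^0V$. For every $B$, there are infinitely many $B$-good eigenforms $\varphi$ with $\xi J_\varphi^{++}(\delta)\ne0$.
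\end{thm}

\subsection{The leading term}
Put $N_*=N_V+2\rho n_\chi+2n_\psi$.

\begin{lem}\label{Llead}
There are $\upsilon$ and $n\ge1$ such that the coefficient of $q^n\ov q^{\,n}$ in $(\xi\otimes\upsilon)\lambda(g_-^{-1}g_+)$ has degree at least $N_*-3N_V-2\kappa$ in $y$.
\end{lem}

\begin{proof}
Let $I_\theta^+=\int_{i\infty}^\tau\theta(z)(\zeta-z)^{2n_\theta}dz$. Let $K^+$ be the iterated integral of these forms along the word $\psi\chi^\rho$, all in the same variable $\zeta$. Denote their conjugates by $I_\theta^-,K^-$. In every word of $g_-^{-1}g_+$, the letters $e^-$ precede the letters $e^+$. So the contractions leave
$$\xi\lambda(g_-^{-1}g_+)=\Big(\sum_{\varepsilon\in\{\pm\}^\kappa}\xi_\varepsilon\bigotimes_iI_{f_i}^{\varepsilon_i}\Big)\otimes\Big(c\,I_\psi^-\otimes(I_\chi^-)^\rho K^++c'\,I_\psi^+\otimes K^-(I_\chi^+)^\rho\Big),$$
where $cc'\ne0$ and some $\xi_\varepsilon\ne0$. Fix such an $\varepsilon$, with $\kappa_+$ plus signs and $\kappa_-$ minus signs. By symmetry we may assume $\kappa_+\ge\kappa_-$. Put
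$$n=\kappa_++\rho+1,\qquad s_0=\sum\varepsilon_in_{f_i},\qquad t'=t+s_0,$$
where $|s_0|\le t\le|s_0|+\kappa$ is to be chosen. Let $\upsilon$ be the coordinate with spins
$$\varepsilon_1n_{f_1},\ \dots,\ \varepsilon_\kappa n_{f_\kappa},\quad -n_\psi+t,\quad n_\psi-t'.$$
By \eqref{loss}, the summand with this $\varepsilon$ and with $c$ has degree at most $N_*-t-t'$. Changing $\varepsilon_i$ lowers this bound by $2n_{f_i}$. The summands with $c'$ have degree at most $N_*-2n_\psi+t$, which is smaller too.

By the equality case of \eqref{loss}, the coefficient of $y^{N_*-t-t'}$ is a series in $q$ times a series in $\ov q$. The first is the product of the top coefficients of the $I^+_{f_i}$ with $\varepsilon_i=+$ and of the coefficient of $K^+$ which lies $t'$ steps below the top. Up to a non-zero constant, the lowest Fourier coefficient of $K^+$ is
$$\int_{w_0>\dots>w_\rho>0}(\zeta-\tau-iw_0)^{2n_\psi}\prod_{a=1}^\rho(\zeta-\tau-iw_a)^{2n_\chi}\ e^{-2\pi\sum w_a}\,dw .$$
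Each of its coefficients in $\zeta-\tau$ is a power of $i$ times a positive number. So the series in $q$ has order exactly $n$.

The series in $\ov q$ is a non-zero multiple of $\big(\sum_mb_m\ov q^{\,m}\big)\big(\sum_ma_m(\psi)m^{-t-1}\ov q^{\,m}\big)$. Here the first factor has order exactly $\kappa_-+\rho$ and does not depend on $t$. The coefficient of $\ov q^{\,n}$ is
$$\sum_{m=1}^{\kappa_+-\kappa_-+1}b_{n-m}\,a_m(\psi)\,m^{-t-1}.$$
Its last term is non-zero, as $\psi$ is $(\kappa+1)$-good. By Vandermonde's determinant, the sum is non-zero for one of the $\kappa+1$ values of $t$. Finally $t+t'\le3N_V+2\kappa$.
\end{proof}

\subsection{Proof of theorem \ref{Tnv}}
Take $\upsilon,n$ from the lemma, and define $D_k$ by \eqref{Dk}. Suppose the theorem is false. By corollary \ref{Cdiag}, $\langle D_ku_\varphi,u_\varphi\rangle=0$ for all $B$-good $\varphi$ of large weight.

\subsubsection{The constant term}
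By \eqref{Gauss}, $D_k$ is a finite sum of products of Toeplitz operators, with coefficients rational in $k$. Lemma \ref{Lcomp} gives an expansion
$$D_k\sim\Pi_k\Big(\sum_{a\ge a_0}k^{-a}G_a\Big)\Pi_k .$$
Every product has a factor containing the $\psi$-letter of $R_0$. Hence the $G_a$ and their derivatives decrease rapidly as $y\to\infty$.

The $G_a$ are $\Gamma$-invariant. Indeed, let $\gamma\in\Gamma$. Since $D_k$ preserves cusp forms, $\Pi_k\sum k^{-a}(G_a-G_a\circ\gamma)$ kills them to all orders. Apply it to the Poincar\'e series of the Bergman kernel at a non-elliptic point $z$, and evaluate at $z$. The kernel concentrates at $z$, so by induction on $a$ each $G_a-G_a\circ\gamma$ vanishes there.

On the fundamental domain, $y^C|u_\varphi|$ is bounded by a power of $k$. So proposition \ref{PHecke} applies, and the $G_a$ have constant term zero. These constant terms are convergent series in $q\ov q$, whose coefficients are Laurent polynomials in $y$ of bounded degree. So each coefficient vanishes.

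Expand $D_k$ in the terms of $h$, and let $D_{k,n}$ be its part of total degree $(n,n)$ in $(q,\ov q)$. It is a finite sum of products \eqref{prod}. By lemma \ref{Lcomp} and the above, it is $O(k^{-A})$ for all $A$. By lemma \ref{Lpole}(ii), the multipliers of its ordered products add up to zero. We contradict this by comparing their poles at $\omega=-n$.

\subsubsection{Products of regular terms}
Work in the free algebra on the terms of $h-1$, modulo the ideal spanned by words which are unordered or contain an exceptional term. Let $t_+,t_-,t_0$ be the sums of the regular terms with $m'=0$, with $m=0$, and with $mm'\ne0$. Then
$$t_+t_0=t_+t_-=t_0t_0=t_0t_-=0,$$
and likewise for their homogeneous components. By \eqref{eps}, the types of $t_+$ have $q\ge0$, and those of $t_-$ have $p\ge0$. Hence \eqref{Gauss} reads
$$1+t_++t_0+t_-=(1+t_++t_0^{q\ge0})\,(1+t_0^{\rm neg})\,(1+t_-+t_0^{p\ge0}),$$
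and $\log D=t_0^{\rm neg}$. Now $\lambda$ only sees monomials with $a^+a^-\ne0$, and $\xi$ only sees negative types. So the ordered regular products in $D_k$ add up to
$$\Pi_k\ (\xi\otimes\upsilon)\lambda(g_-^{-1}g_+)\ \Pi_k .$$
By lemmas \ref{Lpole}(i) and \ref{Llead}, the part of degree $(n,n)$ has a pole of order at least
\begin{equation}\label{main}
k-1+N_*-3N_V-2\kappa .
\end{equation}

\subsubsection{Products with an exceptional term}
By (E), such a product has exactly one exceptional factor. Suppose it is ordered. By lemma \ref{Lpole}(i), its pole has order $k-1+N_*$ minus a sum of \emph{losses}, one for each factor. The loss is
$$N-s=2N^--\epsilon\ \hbox{ (early)},\qquad N-c\ \hbox{ (central)},\qquad N+s=2N^++\epsilon\ \hbox{ (late)}.$$
By (R), an early regular factor has $N^-=0$ and a late one has $N^+=0$. So every regular factor loses at least $|\epsilon|$. By (E), the exceptional factor loses at least $2n_0-w-|\epsilon|$.

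The total spin is zero, and $\lambda$ forces the signs of the $\chi$- and $\psi$-letters to balance. Hence $|\sum\epsilon|\le N_V$. So the exceptional $|\epsilon|$ is at most $N_V$ plus the sum of the regular ones. The total loss is therefore at least
$$2n_0-w-N_V=3N_V+5w>3N_V+2\kappa .$$
These products cannot cancel the pole \eqref{main}. This proves theorem \ref{Tnv}.\qed

\subsection{Proof of theorem \ref{T1}}
Let $\sigma:V\to\Der\g$ be $S$-equivariant, with values of the form \eqref{bdelta} and arithmetic parts $\delta_v$. By Schur's lemma, the trace of $J_\varphi(\delta_v)$ over $L_\varphi$ equals $v\otimes\mathsf t_{\varphi\chi\psi}(\sigma)$, where
$$\mathsf t_{\varphi\chi\psi}(\sigma)\in\Hom_{\sll}(U_j,U_*\otimes U_j).$$
Say that $\sigma$ is \emph{visible} if, for all $\chi,\psi$ as in theorem \ref{Tnv} and all $B$, there are infinitely many $B$-good $\varphi$ with $\mathsf t_{\varphi\chi\psi}(\sigma)\ne0$. Theorem \ref{T1} is contained in the following.

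\begin{cor}\label{Cvis}
If $\ell(V)>0$ and $0\ne\xi\in E_V$, then $\sigma_V^\xi$ is visible.
\end{cor}

\begin{proof}
The Frobenius $F_\infty\in S$ exchanges the lines of $e_\varphi^\pm$, and negates both $\delta$ and $\xi$. Hence $\xi J^{--}_\varphi(\delta)=\xi J^{++}_\varphi(\delta)$, and $\mathsf t_{\varphi\chi\psi}(\sigma_V^\xi)=2\,\xi J_\varphi^{++}(\delta)$.
\end{proof}

\section{Freeness}\label{sFree}

Theorem \ref{T2} follows from corollary \ref{Cvis} and the next proposition.

\begin{prop}\label{Pfree}
For each $V$ with $\ell(V)>0$, let $\mathcal E_V\subset\Hom_S(V,\Der\g)$ be a finite-dimensional space whose non-zero elements are visible. Then $\mathbb L(\bigoplus_V\mathcal E_V\otimes V)$ injects into $\Der\g/\ad(\g)$.
\end{prop}

\subsection{Preliminaries}
A relation involves finitely many types, so we restrict to these. Now let $\Sigma$ be the set of all their eigenforms, and put $H_\Sigma=\bigoplus_{f\in\Sigma}H_f$. Call the other eigenforms, and their letters, \emph{auxiliary}. Let $\mathcal N_{\kappa,\ell}$ be the sum of the spaces $\mathcal E_V\otimes V$ with given $\kappa$ and $\ell$. For $x\in\mathcal N_{\kappa,\ell}$, let $\delta_x$ be its arithmetic part, acting on $T(H)^\wedge$. Equivariance under $S$ gives:
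\begin{itemize}
\item[(a)] For auxiliary $\theta$, the derivation $\delta_x$ commutes with $\SL(L_\theta)$. In particular it preserves the \emph{$\theta$-charge}: the number of letters $e_\theta^+$ minus the number of letters $e_\theta^-$.
\item[(b)] For an auxiliary letter $z$, every word in $\delta_x(z)$ without Eisenstein letters has length $1+\kappa+\ell$, and has at least $\kappa$ letters in $H_\Sigma$.
\end{itemize}

Write $\theta^\pm$ for a letter in $e^\pm_\theta\otimes U_{n_\theta}$, and $\ell=2\rho+2$. A \emph{block} is a shuffle of $\kappa$ letters of $H_\Sigma$ with a word $(\chi^-)^\rho\,\psi^-(\chi^+)^\rho$. Its \emph{value} is its image in $\Sym(H_\Sigma)\otimes R_1$. In $\delta_x(\varphi^+)$, keep only the words
$$(\hbox{block})\ \varphi^+\,\psi^+ ,$$
and replace the block by its value. This defines an $\sll$-equivariant map
$$c_{\varphi\chi\psi}(x):U_{n_\varphi}\to Z\otimes U_{n_\psi},\qquad Z=\Sym^\kappa(H_\Sigma)\otimes U_{2\rho n_\chi+n_\psi}\otimes U_{n_\varphi}.$$

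\begin{lem}\label{Lc}
Let $0\ne x\in\mathcal N_{\kappa,\ell}$. Let $\chi\ne\psi$ have large weights, with $\psi$ $(\kappa+1)$-good. For every $B$, there are infinitely many $B$-good $\varphi$ with $c_{\varphi\chi\psi}(x)\ne0$.
\end{lem}

\begin{proof}
The map $c_{\varphi\chi\psi}$ is equivariant for $\prod_{f\in\Sigma}\SL(L_f)$, so we may assume $x=\sigma\otimes v$. The coefficient of a word $\mathsf B\,\varphi^+\psi^+$ in $\ad(J)(\varphi^+)$ is minus the pairing of $J$ with the shuffle of $\mathsf B$ and $\psi^+$. So $-c_{\varphi\chi\psi}(x)$ is the component of $\sum\pi(J_a)\otimes z_a$ with $z_a=\varphi^+$, with $\psi^+$ in $R_0$, and with $(\chi^-)^\rho\psi^-(\chi^+)^\rho$ in $R_1$. The invariants of $\mathrm{End}(L_\varphi)$, of $L_\psi^{\otimes2}$ and of $(\Sym^\rho L_\chi)^{\otimes2}$ are lines, on which these coordinates do not vanish. By (a), therefore, $c_{\varphi\chi\psi}(x)=0$ would force $\mathsf t_{\varphi\chi\psi}(\sigma)=0$.
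\end{proof}

\subsection{Proof of proposition \ref{Pfree}}
Let $Q\ne0$ be a Lie polynomial, and expand it in the tensor algebra. Its components lie in the spaces $\mathcal N_{\kappa_m,\ell_m}\otimes\cdots\otimes\mathcal N_{\kappa_1,\ell_1}$, where the rightmost factor acts first. Among the non-zero components, first minimise $\sum\kappa_i$, then minimise $m$, and then maximise $(\kappa_1,\dots,\kappa_m)$ lexicographically. Let $Q_0$ be such a component.

Take distinct auxiliary eigenforms $\psi_0,\dots,\psi_m,\chi_1,\dots,\chi_m$. Consider the words
\begin{equation}\label{pattern}
\mathsf B_1\,\psi_0^+\ \mathsf B_2\,\psi_1^+\ \cdots\ \mathsf B_m\,\psi_{m-1}^+\ \psi_m^+ ,
\end{equation}
where $\mathsf B_i$ is a block for $(\kappa_i,\ell_i,\chi_i,\psi_i)$. Let $\Theta$ be the linear map which kills all other words, and replaces each block by its value. The \emph{$i$-th tail} is the sequence of auxiliary letters from $\mathsf B_i$ to the end.

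The letter $\psi_0^+$ occurs once in \eqref{pattern}, and is neither first nor last. So $\Theta[c,\psi_0^+]=0$ for all $c\in\g$. Since $Q(\sigma)$ and $Q(\delta)$ differ by an inner derivation, it suffices to make $\Theta\,Q(\delta)(\psi_0^+)$ non-zero.

\subsubsection{Substitutions}
Let $Y$ be a homogeneous component of the result of applying a non-empty product of the $\delta_x$ to a letter $z$. It is a Lie polynomial. We claim:
\begin{itemize}
\item[$(*)$] If $\Theta(uYv)\ne0$ for some words $u,v$, then $z$ is a letter $\psi_i^+$. The auxiliary letters of $Y$ are either $\psi_i^+$ alone, or the $(i+1)$-st tail.
\end{itemize}
The auxiliary letters of $Y$ form a consecutive segment of those in \eqref{pattern}. By (a), this segment has the same charges as $z$.

Suppose it contains both $\psi_i^-$ and $\psi_i^+$, with $i$ minimal. Then it contains an unmatched $\psi_{i-1}^+$. So $z$ is a letter $\psi_{i-1}^+$, and all other charges vanish. If $i<m$, the segment contains $\psi_{i+1}^-$, hence $\psi_{i+1}^+$, and so on to the end. The $\chi_i$-charge forces it to contain all auxiliary letters of $\mathsf B_i$. By minimality it does not contain $\psi_{i-2}^+$. So it is the $i$-th tail.

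Otherwise the segment is empty, or a single letter, or $(\chi_i^-)^a\psi_i^-(\chi_i^+)^a$ with $a\ge1$. Unless it is a single $\psi_i^+$, the polynomial $Y$ lies inside one block. It has length at least two, as the $\delta_x$ lower the weight. If it contains a letter of $H_\Sigma$, its value is zero, because these letters are central. If not, then $z$ is a letter $\psi_i^-$, and the value of $Y$ is given by an equivariant map $U_{n_{\psi_i}}\to U_{2an_{\chi_i}+n_{\psi_i}}$. This is zero too, which proves $(*)$.

\subsubsection{The contributing monomials}
Consider a monomial $\delta_{x_{m'}}\cdots\delta_{x_1}$ of $Q$, with $x_i\in\mathcal N_{\kappa_i',\ell_i'}$, which contributes to $\Theta\,Q(\delta)(\psi_0^+)$.

Take the ideal generated by the Eisenstein letters and by the images of all non-auxiliary letters under non-empty products of the $\delta_x$. It is stable under the $\delta_x$, and $\Theta$ kills it by $(*)$. So we may discard Eisenstein letters, and let the $\delta_x$ act on auxiliary letters only. Then (b) gives $\sum\kappa_i'\le\sum\kappa_i$, and equality holds by the choice of $Q_0$. Hence we may keep only the part of $\delta_{x_i}$ which creates exactly $\kappa_i'$ letters of $H_\Sigma$. That part creates $\ell_i'\ge2$ auxiliary letters. The proof of $(*)$ applies to these truncated derivations too.

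Apply $\delta_{x_1}$, and distribute the remaining derivations over the letters of the resulting words by the Leibniz rule. A letter which receives a derivation acquires at least three auxiliary descendants. By $(*)$ these form a tail. Every tail contains $\psi_m^+$, so a single letter receives all the remaining derivations, and its tail is strictly shorter than the previous one. Iterating gives $m'\le m$, so $m'=m$ by the choice of $Q_0$. Therefore $\delta_{x_i}$ acts on the letter $\psi_{i-1}^+$, whose descendants form the $i$-th tail. In particular $\ell_i'=\ell_i$.

All letters created after step $i$ lie to the right of $\psi_{i-1}^+$. Thus
$$\kappa_1+\dots+\kappa_i\le\kappa_1'+\dots+\kappa_i'\qquad\hbox{for all }i.$$
By lexicographic maximality, $\kappa_i'=\kappa_i$ for all $i$. It follows that step $i$ produces exactly the word $\mathsf B_i\,\psi_{i-1}^+\psi_i^+$.

So only $Q_0$ contributes. Writing $c_i=c_{\psi_{i-1}\chi_i\psi_i}$, its contribution is its image under
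\begin{equation}\label{chain}
x_m\otimes\cdots\otimes x_1\longmapsto(1\otimes c_m(x_m))\circ\cdots\circ(1\otimes c_2(x_2))\circ c_1(x_1).
\end{equation}

\subsubsection{Choice of the eigenforms}
Let $B=1+\max\kappa_i$. Choose the $\chi_i$ and a $B$-good $\psi_m$, distinct and of large weight. By lemma \ref{Lc}, there is a $B$-good $\psi_{m-1}$ of still larger weight such that $(c_m\otimes1\otimes\cdots\otimes1)Q_0\ne0$. Choose $\psi_{m-2},\dots,\psi_0$ successively in the same way. We obtain $(c_m\otimes\cdots\otimes c_1)Q_0\ne0$.

For an irreducible $\sll$-module $U$, composition
$$\Hom_{\sll}(U,Z')\otimes\Hom_{\sll}(U',Z\otimes U)\longrightarrow\Hom_{\sll}(U',Z\otimes Z')$$
is injective, since $\Hom_{\sll}(U,Z')\otimes U\to Z'$ is. Hence \eqref{chain} does not kill $Q_0$. This proves proposition \ref{Pfree}, and theorem \ref{T2}.\qed

\subsection{Algebraic generators}
Let $K\subset\ov\Q$ be the field of all totally real algebraic numbers. In the Betti realisation, the $L_f$, the group $S$ and the maps $\mathsf t_{\varphi\chi\psi}$ are defined over $K$. Let $\mathfrak k$ be the completed graded Lie algebra of the unipotent radical of the Tannaka group of $\Hc$, over $K$. Then $\nu$ comes from a complex point of $\mathfrak k$.

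An element $t=\xi\otimes x$ of $V^\vee\otimes\mathfrak k$ defines $\sigma(t)=(\xi\otimes\mathrm{id})x_V\in\Hom_S(V,\Der\g)$. An extension class $c\in\mathrm{Ext}^1_{\Hc\otimes K}(K,V)$ is a homomorphism $\mathfrak k\to V$, and $c(\nu)$ is its real regulator. Put $\langle t,c\rangle=\xi(c(x))$, and extend both definitions linearly.

\begin{cor}\label{Crat}
For each $V$ with $\ell(V)>0$, let $c_1,\dots,c_{e(V)}$ be extension classes whose real regulators form a basis. There are $\ov\Q$-rational elements $t_1,\dots,t_{e(V)}$ of $V^\vee\otimes\mathfrak k$, dual to the $c_i$, such that the subspaces $\sigma(t_i)(V)$, for all $i$ and $V$, freely generate a Lie algebra.
\end{cor}

\begin{proof}
Fix $V$. By proposition \ref{Pfree}, after a change of basis it suffices to arrange two things: that $\det\langle t_i,c_j\rangle\ne0$, and that every non-trivial combination of the $\sigma(t_i)$ is visible. Both hold for $t_i=\xi_i\otimes\nu$, where $(\xi_i)$ is a basis of $E_V$. For each $\chi,\psi,B$ and each lower bound on the weight of $\varphi$, visibility is witnessed there by a non-zero minor formed from the coordinates of the $\mathsf t_{\varphi\chi\psi}(\sigma(t_i))$.

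We thus have countably many non-zero polynomials over $K$. They are multilinear in $t_1,\dots,t_{e(V)}$, and involve countably many independent continuous coordinates. The values of these coordinates can be prescribed freely. Since $[\ov\Q:K]$ is infinite, we can choose values $\alpha_1,\alpha_2,\ldots\in\ov\Q$ with $\alpha_a\notin K(\alpha_1,\dots,\alpha_{a-1})$. Their square-free monomials are linearly independent over $K$, so none of the polynomials vanishes.
\end{proof}

\end{document}
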